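\documentclass{llncs}
\usepackage{amsmath,amsfonts,amssymb}
\def\R{{\mathbb{R}}}
\def\E{{\mathbb{E}}}
\def\F{{\mathbb{F}}}
\def\one{{\mathbf{1}}}
\def\eps{\varepsilon}
\def\calh{{\mathcal{H}}}
\def\cala{{\mathcal{A}}}
\def\calg{{\mathcal{G}}}
\def\calm{{\mathcal{M}}}
\def\calw{{\mathcal{W}}}
\def\hph{\hat\varphi}

\title{Almost-Euclidean subspaces of $\ell_p^N$ via trees of tensor products:
an explicit and optimal construction for $p>2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
For $p>2$, the largest almost-Euclidean subspaces of $\ell_p^N$ have dimension
$\Theta(N^{2/p})$. The classical proof picks the subspace at random, and explicit
examples of this dimension have been available only when $p$ is an even integer.
We construct such subspaces for every real $p>2$. The construction runs in
deterministic polynomial time, has distortion $1+\eps$, and attains the optimal
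dimension up to a constant factor. The resulting embedding can be applied to a
vector in $O(N)$ arithmetic operations. We start from the tensoring method of
Indyk and Szarek, and show how to use an unbounded number of tensor factors
without letting their losses accumulate.
\end{abstract}

\section{Introduction}

Let $p>2$, and suppose that an $N\times n$ matrix $A$ embeds $\ell_2^n$ into
$\ell_p^N$ with {\em distortion} $D$. After scaling, this means that
\begin{equation}\label{e:dist}
\|x\|_2\le \|Ax\|_p\le D\|x\|_2\qquad\mbox{for all }x\in\R^n .
\end{equation}
Every row of $A$ then has length at most $D$. Integrating $\|Ax\|_p^p$ against the
Gaussian measure gives
\begin{equation}\label{e:lower}
D\ge \gamma_p^{-1}\sqrt n\,N^{-1/p},
\end{equation}
where $\gamma_p$ is the $L_p$ norm of a standard Gaussian variable. Bounded
distortion therefore forces $n=O(N^{2/p})$. The sharp form of Dvoretzky's theorem
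for $\ell_p^N$ \cite{BDGJN,FLM} says that this is the only obstruction: a random
subspace of dimension $c(p,\eps)N^{2/p}$ has distortion $1+\eps$. For $1\le p<2$
the corresponding dimension is proportional to $N$.

A long-standing problem is to match these bounds by {\em explicit}
subspaces.\footnote{As in \cite{IS}, this means that a deterministic algorithm
outputs a basis in time polynomial in $N$. The numbers $p$ and $\eps$ are fixed.}
For $p=1$, the constructions of Indyk \cite{Ind} and of Guruswami, Lee and Razborov
\cite{GLR} lose an unbounded factor, in the dimension and in the distortion
respectively. Indyk and Szarek \cite{IS} lose only constants, but need $N^\gamma$
random bits.

Optimal explicit subspaces are known when $p$ is an even integer, because
$\|Ax\|_p^p$ is then a polynomial in $x$. Rudin \cite{Rud} obtained bounded
distortion from characters. K\"onig \cite{Kon} found isometric embeddings for
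$p=4$. Schechtman's argument \cite{Sch}, based on the deterministic sparsification
of \cite{BSS}, gives distortion $1+\eps$ for all even $p$. None of this applies to
other exponents. For $p=2+4/d$ with $d$ an integer, the discrete restriction
theorem of Bourgain and Demeter \cite{BD} yields the right dimension with
distortion $N^{o(1)}$. Bourgain's $\Lambda(p)$ sets \cite{Bou} have the right size
and bounded distortion for all $p>2$, but they are random. The recent optimal
embedding theorems for general subspaces of $L_p$ \cite{PT,DK} are existence
results as well. Szarek and Wolff \cite{SW} survey the situation and ask for
explicit or efficiently generated $\Lambda(p)$ sets, especially for $2<p<4$.
To our knowledge, there has been no finite $p\ge1$, other than the even integers,
for which explicit subspaces of any kind attain the optimal dimension with bounded
distortion. Figure~\ref{f:table} summarizes the case $p>2$.

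\begin{figure}
\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
Reference & Exponent $p$ & Distortion & Construction\\
\hline
\cite{BDGJN,FLM} & any $p>2$ & $1+\eps$ & random\\
\cite{Bou} & any $p>2$ & $O(1)$ & random characters\\
\hline
\cite{Rud} & even integer & $O(1)$ & explicit characters\\
\cite{Sch} & even integer & $1+\eps$ & explicit\\
\cite{BD} & $2+4/d$ & $N^{o(1)}$ & explicit characters\\
This paper & any $p>2$ & $1+\eps$ & explicit\\
\hline
\end{tabular}
\caption{Subspaces of $\ell_p^N$ of the optimal dimension $\Omega(N^{2/p})$.
Implied constants may depend on $p$ and $\eps$.}
\label{f:table}
\end{center}
\end{figure}

\paragraph{Our result} We solve the problem for all $2<p<\infty$.

\begin{theorem}\label{main}
Let $2<p<\infty$ and $\eps\in(0,1)$. There are a constant $C(p,\eps)$ and a
deterministic algorithm which, given $n$, outputs in time polynomial in $n$ a
rational $N\times n$ matrix $A$ with $N\le C(p,\eps)\,n^{p/2}$ such that
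\[
(1-\eps)\,\gamma_r\|x\|_2\le N^{-1/r}\|Ax\|_r\le(1+\eps)\,\gamma_r\|x\|_2
\]
for all $x\in\R^n$ and all $r\in[1,p]$. It also outputs a linear circuit of size
$O_{p,\eps}(N)$ that computes $x\mapsto Ax$.
\end{theorem}

It follows that (\ref{e:lower}) is attained explicitly in every dimension.

\begin{corollary}\label{all}
Let $2<p<\infty$. For all $n\le N$ there is an explicit embedding of $\ell_2^n$
into $\ell_p^N$ with distortion $O_p(1+\sqrt n\,N^{-1/p})$.
\end{corollary}

Our constants deteriorate as $p\to2$, and the theorem does not give explicit
subspaces of proportional dimension in $\ell_1^N$. Also, our subspaces are not
spanned by characters, so the question of \cite{SW} on $\Lambda(p)$ sets is not
settled here.

\paragraph{Overview of techniques} We take two ideas from \cite{IS}. One is to
build a large embedding from tensor products of small ones. The other is to work
with Hilbert space valued functions, and to return to scalars only at the end.
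The $k$-th tensor power of a good embedding of constant size is explicit, but its
distortion is exponential in $k$. To see why, contract a vector with random rows
of the small matrix, one tensor factor at a time. The squared lengths
$F_0,F_1,\ldots$ form a martingale, whose moment of order $p/2$ must be bounded.
This moment grows at every step for two reasons: ordinary fluctuations, and rare
spikes that occur when the vector is aligned with a row.

To control spikes, we let the matrix used at a step depend on the rows chosen
earlier. This gives a tree of product vectors, which we choose so that different
branches are nearly orthogonal. Only a few branches can then spike together.
Consequently, a run of spikes also has to pay for some of the steps that precede
it. This gain lets us use trees whose size has an exponent slightly {\em below}
the critical value $p/2$.

Part of the saving is spent on fluctuations. After many steps we group the leaves
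along the edges of an expander, which replaces $F$ by a local average. This
enlarges the remaining Hilbert space a little. We repeat the whole procedure
$O(\log\log n)$ times, until that space has constant dimension, and the errors of
the stages form a rapidly convergent series. Spikes at the very beginning have no
preceding steps. The rest of the saving is spent on them, by starting from many
trees at once.

Several of the ingredients have precedents. {\L}aba and Wang \cite{LW} used trees
of randomly translated $\Lambda(p)$ sets to obtain near-optimal restriction
estimates. The separation of branches is a Euclidean analogue of Schulman's tree
codes \cite{Schu}. Lemmas \ref{steep} and \ref{peaks} are $TT^*$ arguments in the
manner of Tomas \cite{Tom}, and the stopping time in Lemma~\ref{moment} is a form
of F.~Riesz's rising sun argument. The expander is a minor variant of a small-bias
set from \cite{AGHP}. Reducing the dimension of the Euclidean blocks in
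$O(\log\log n)$ stages is also the scheme of \cite{Ind}.

\section{Tensoring along a tree}\label{s:trees}

\paragraph{Norms and contractions} From now on $|\cdot|$ is the Euclidean norm and
$\|\cdot\|$ is the operator norm. Finite sets carry the uniform probability
measure, and $\|f\|_{L_r}=(\E|f|^r)^{1/r}$. The letter $\calh$ denotes an arbitrary
Euclidean space. For $\varphi\in\R^d$ and $x\in\R^d\otimes\calh$, we write
$\varphi^*x\in\calh$ for the contraction of $\varphi$ with the leading tensor
factor of $x$.

\paragraph{Parameters} Put $q=p/2$ and $\sigma=0.57$. Fix a rational number $Q$
such that $c:=Q-q$ lies in $(0,(q-1)/80]$. Let $0<\zeta\le\eta\le c$, with
$s:=q-\eta$ rational. The values of $\eta$ and $\zeta$ will be chosen in
Section~\ref{s:constr}. {\em Whenever $O(\cdot)$ appears in an exponent, the
implied constant depends on $p$ only.}

Let $m$ be a power of $4$, large in terms of all these numbers, such that $m^s$ and
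$m^Q$ are powers of $2$. In particular we assume $m^\zeta\ge4$ and
$\sum_{l\ge1}m^{-0.02l}\le1/4$. For $i\ge1$ set
\[
(m_i,t_i)=(m,m^Q)\ \mbox{ if $i$ is odd},\qquad
(m_i,t_i)=(m^2,m^{3s-Q})\ \mbox{ if $i$ is even},
\]
and write $M(a,b)=m_{a+1}\cdots m_b$ and $T(a,b)=t_{a+1}\cdots t_b$. Since
$0<Q-s\le(Q-1)/40$, we have
\begin{equation}\label{e:sizes}
m_i^{1+0.95(Q-1)}\le t_i\le m_i^Q,\qquad T(0,b)\ge M(0,b)^s .
\end{equation}
The last inequality is an equality when $b$ is even.

\medskip
The building blocks are two matrices of constant size.

\begin{lemma}\label{frame}
For each of the two pairs $(d,t)=(m_i,t_i)$ there are rational vectors
$f_1,\ldots,f_t\in\R^d$ with the following properties.
\begin{enumerate}
\item[(i)] $|f_l|^2=d$ for all $l$, and $\frac1t\sum_l f_lf_l^*=I$.
\item[(ii)] All coordinates of the $f_l$ have modulus at most $d^{0.01}$, and
$|\langle f_l,f_{l'}\rangle|\le d^{0.52}$ for $l\ne l'$.
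\item[(iii)] For every unit vector $x\in\R^d\otimes\calh$, the numbers
$r_l=|f_l^*x|^2$ satisfy $\frac1t\sum_l r_l^Q\,\one_{\{r_l\le d^\sigma\}}\le m^\zeta/4$.
\end{enumerate}
\end{lemma}
{\em Proof }\ Take the rows of $t/d$ independent Haar orthogonal matrices,
multiplied by $\sqrt d$. Then (i) holds. By concentration on the sphere, (ii) holds
with probability tending to $1$ as $m\to\infty$.

If $g$ is a standard Gaussian vector in $\R^d$, $\theta=g/|g|$, and $P$ is a
coordinate projection, then $d|P\theta|^2=\E(|Pg|^2\mid\theta)$. So Jensen's
inequality gives $\E\exp(\frac14\sum_{l\in E}\langle f_l,x\rangle^2)\le2^{\#E/2}$
for each unit $x\in\R^d$ and each set of indices $E$. Take a union bound over $E$
and over a $\frac12$-net of $5^d$ points. With probability tending to $1$,
\[
\Big\|\sum_{l\in E}f_lf_l^*\Big\|\le C_0(d+\#E\log t)\qquad\mbox{for all }E,
\]
where $C_0$ is an absolute constant. We may take all these inequalities to be
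strict. Rational orthogonal matrices are dense in the orthogonal group, so the
$f_l$ can be made rational.

The last bound is unchanged by tensoring with the identity of $\calh$. Applied to
$E=\{l:r_l>2C_0\log t\}$, it gives $\sum_{l\in E}r_l\le2C_0d$. The average in (iii)
is thus at most $(2C_0\log t)^Q+2C_0d^{1+\sigma(Q-1)}/t$. By (\ref{e:sizes}) this
is at most $m^\zeta/4$ for large $m$. \qed

\paragraph{Trees} In a {\em tree of depth $k$}, each node of depth $i-1<k$ has
$t_i$ children and carries a diagonal $m_i\times m_i$ matrix of signs. The edge to
its $l$-th child is labelled by this matrix applied to $f_l$. The labels below any
one node still satisfy Lemma~\ref{frame}. For a node $w$ of depth $b$, let
$\varphi_w\in\R^{M(0,b)}$ be the tensor product of the labels on the path from the
root to $w$, and let $\hph_w=M(0,b)^{-1/2}\varphi_w$, a unit vector. Two distinct
nodes of equal depth {\em split at $a$} if their last common ancestor has depth $a$.

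\begin{lemma}\label{forest}
Given $k$ and $R$, one can construct $R$ trees of depth $k$, in time polynomial in
$R\,T(0,k)$, such that any two distinct nodes $w,w'$ of the same depth $b$ satisfy
\[
|\langle\hph_w,\hph_{w'}\rangle|\le
\begin{cases}
M(a,b)^{-0.46}&\mbox{if they are in one tree and split at }a,\\
R^{\zeta}M(0,b)^{-0.46}&\mbox{if they are in different trees.}
\end{cases}
\]
\end{lemma}
We call such a family a {\em forest}.

\medskip\noindent
{\em Proof }\ Fix a multiple $h$ of $100$ with $h>\max(50Q,1/\zeta)$. Let
$\mu(w,w')$ be $|\langle\hph_w,\hph_{w'}\rangle|$ multiplied by $M(a,b)^{0.46}$ in
the first case, and by $R^{-1/(2h)}M(0,b)^{0.46}$ in the second. Order the nodes of
each depth lexicographically, with the index of the tree first. It suffices to
ensure that
\[
\Phi(w):=\sum_{w'<w}\mu(w,w')^{2h}\le1
\]
for all $w$. This holds for the roots.

We choose the signs depth by depth, and in increasing order within a depth. Let $v$
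be the current node, of depth $b-1$, and put $(d,t)=(m_b,t_b)$. Suppose for a moment
that its signs $\epsilon_1,\ldots,\epsilon_d$ are random. If $w$ is a child of $v$
and $w'$ is a child of some $v'<v$, then
\[
\mu(w,w')=\mu(v,v')\,d^{-0.54}\Big|\sum_{i\le d}\epsilon_i\alpha_i\Big|,
\]
where the $\alpha_i$ are already fixed and $\sum\alpha_i^2\le d^{1.02}$ by
Lemma~\ref{frame}. Khintchine's inequality gives
$\E\mu(w,w')^{2h}\le(2h)^hd^{-0.06h}\mu(v,v')^{2h}$. If $w$ and $w'$ are both
children of $v$, then $\mu(w,w')^{2h}\le d^{-0.04h}$. Hence the expected sum of
$\Phi(w)$ over the children of $v$ is at most
\[
t^2\big((2h)^hd^{-0.06h}\,\Phi(v)+d^{-0.04h}\big)\le1,
\]
because $t\le d^Q$ and $m$ is large. We find suitable signs by trying all $2^d$
choices, which is a constant number. \qed

\paragraph{Steep nodes} Fix a tree of depth $k$ and an input
$x\in\R^{M(0,k)}\otimes\calh$. Put $x_w=\varphi_w^*x$ and $F(w)=|x_w|^2$. Choose a
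leaf uniformly at random, let $F_i$ be the value of $F$ at its ancestor of depth
$i$, and let $\E_i$ denote expectation conditional on that ancestor. By
Lemma~\ref{frame}(i),
\[
\E_aF_b=F_a\quad\mbox{and}\quad F_b\le M(a,b)F_a\qquad(a\le b).
\]
A node of depth $b$ is {\em steep from $a$} if, along the path to it,
\[
F_b>M(i,b)^\sigma F_i\qquad\mbox{for all }a\le i<b.
\]
We denote this event by $S(a,b)$. It always holds when $a=b$. Two nodes of depth
$b$ that split at $i$ are {\em separated} if
$|\langle\hph_w,\hph_{w'}\rangle|\le M(i,b)^{-0.45}$.

\begin{lemma}\label{steep}
Let $v$ be a node of depth $a$. Let $E$ be a set of descendants of $v$ of depth $b$
which are steep from $a$ and pairwise separated. Then
$\sum_{w\in E}F(w)\le2M(a,b)F(v)$.
\end{lemma}
{\em Proof }\ We use induction on $b-a$, and may assume that $b>a$ and
$E\ne\emptyset$. Write $M=M(a,b)$. For a node $u$, let $E_u$ be the part of $E$
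below $u$, and put $\Sigma_u=\sum_{w\in E_u}F(w)$ and $\Sigma=\Sigma_v$. Let
$\psi_w$ be the product of the labels from $v$ to $w$, and let
$y=\sum_{w\in E}\psi_w\otimes x_w$. Then $\Sigma=\langle x_v,y\rangle$, so
$\Sigma^2\le F(v)|y|^2$. By separation,
\[
|y|^2\le M\Sigma+M\sum_{i=a}^{b-1}M(i,b)^{-0.45}
\sum_{u\ {\rm of\ depth}\ i}\Big(\sum_{w\in E_u}|x_w|\Big)^2 .
\]
If $E_u\neq\emptyset$, then $F(u)>0$, and by steepness the last square is at most
$\Sigma_u^2/(M(i,b)^\sigma F(u))$. For $i>a$ the inductive hypothesis bounds this
by $2M(i,b)^{0.43}\Sigma_u$. Therefore
\[
\Sigma^2\le MF(v)\Sigma\Big(1+2\sum_{a<i<b}M(i,b)^{-0.02}\Big)+M^{-0.02}\Sigma^2
\le\tfrac32MF(v)\Sigma+\tfrac14\Sigma^2 ,
\]
which gives the claim. \qed

\medskip
The proof does not use the number of children of a node. So the lemma also applies
to several trees with a common input, whose roots have been merged into one.

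Next we cut the random path into pieces, starting from the leaf. Put $b_0=k$. If
$S(0,b_l)$ holds, stop and set $J=b_l$. Otherwise let $b_{l+1}$ be the largest
$a<b_l$ with $F_{b_l}\le M(a,b_l)^\sigma F_a$, and continue. The next lemma says
that, after depth $J$, even the moment of order $Q>q$ grows very slowly.

\begin{lemma}\label{moment}
Suppose that there are $\Lambda\ge1$ and a depth $a_0$ such that, for all $a\le b$,
\begin{equation}\label{e:hyp}
\E_a\big(F_b\one_{S(a,b)}\big)\le2\Lambda_{a,b}\frac{M(a,b)}{T(a,b)}F_a ,
\end{equation}
where $\Lambda_{a,b}=\Lambda$ if $a<a_0<b$, and $\Lambda_{a,b}=1$ otherwise. Then
for $0\le b\le k$,
\[
\E_b\big(F_k^Q\one_{\{J=b\}}\big)\le\Lambda M(0,k)^\zeta F_b^Q\one_{S(0,b)} .
\]
\end{lemma}
{\em Proof }\ For $a<b$, let $B(a,b)$ be the event that $S(a+1,b)$ holds and
$F_b\le M(a,b)^\sigma F_a$. We claim that
\begin{equation}\label{e:block}
\E_a\big(F_b^Q\one_{B(a,b)}\big)\le\Lambda_{a+1,b}\,\frac{m^\zeta}2\,F_a^Q .
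\end{equation}
Put $M'=M(a+1,b)$ and $\Lambda'=\Lambda_{a+1,b}$. On $B(a,b)$ we have
$F_{a+1}\le m_{a+1}^\sigma F_a$. There are three cases.

If $b=a+1$, then (\ref{e:block}) follows from Lemma~\ref{frame}(iii).

If $M'=m$, then $T(a+1,b)=m^Q$ and $F_b\le mF_{a+1}$. So (\ref{e:hyp}) gives
$\E_{a+1}(F_b^Q\one_{S(a+1,b)})\le2\Lambda'F_{a+1}^Q$, and Lemma~\ref{frame}(iii)
again yields (\ref{e:block}).

In the remaining case, either $M'=m^2$ and $m_{a+1}=m$, or $M'\ge m^3$. Thus
$M(a,b)\le(M')^{5/3}$, and so $F_b\le(M')^{0.95}F_a$ on $B(a,b)$. By
(\ref{e:hyp}) and (\ref{e:sizes}), the left side of (\ref{e:block}) is at most
\[
(M')^{0.95(Q-1)}\,\frac{2\Lambda'M'}{T(a+1,b)}\,F_a^Q\le2\Lambda'F_a^Q .
\]
This proves the claim.

If $J=b$, then $S(0,b)$ holds, and there is a sequence $b=b_l<\cdots<b_0=k$ for
which all the events $B(b_{i+1},b_i)$ hold. For a fixed sequence, apply
(\ref{e:block}) repeatedly, starting from the leaf. The factor $\Lambda$ occurs at
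most once, so the sequence contributes at most $\Lambda(m^\zeta/2)^kF_b^Q$. There
are at most $2^k$ sequences, and $m^k\le M(0,k)$. \qed

\medskip
The following proposition contains all the moment estimates that we need.

\begin{proposition}\label{tree}
Consider a forest of $R$ trees of even depth $k\ge2$. Let $M=M(0,k)$,
$\lambda\ge1$ and $|x|=1$.
\begin{enumerate}
\item[(a)] In each tree, $\E F_k^s\le M^{2\zeta}$ and $\E F_k^q\le M^{\eta+2\zeta}$.
\item[(b)] Give all trees the input $x$, and take expectations over all leaves of
the forest. If $\lambda\ge R^{200\zeta}$, there is a set $Z$ of leaves with
\[
\E\big(F_k^s\one_Z\big)\le M^{2\zeta}/R,\qquad
\E\big(F_k^q\one_{\{F_k>\lambda\}}\one_{Z^c}\big)\le M^{\eta+2\zeta}\lambda^{-c/2}.
\]
\item[(c)] Take one of the trees. Attach to its $M^s$ leaves, in any order, the
trees of a second forest of $M^s$ trees of depth $k'$, where $M(0,k')\le M^{1/4}$.
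In the resulting tree,
\[
\E\big(F_{k+k'}^q\one_{\{F_k\le M^{1/4},\ F_{k+k'}>\lambda F_k\}}\big)
\le M^{O(\eta)}\lambda^{-c/2}.
\]
\end{enumerate}
\end{proposition}
{\em Proof }\ In any tree of depth $K$ that satisfies (\ref{e:hyp}),
Lemma~\ref{moment} implies
\begin{align}
\E_b\big(F_K^s\one_{\{J=b\}}\big)&\le\Lambda M(0,K)^\zeta F_b^s\one_{S(0,b)},
\label{e:s}\\
\E_b\big(F_K^q\one_{\{J=b,\ F_K>\sqrt\lambda F_b\}}\big)
&\le\lambda^{-c/2}\Lambda M(0,K)^\zeta F_b^q\one_{S(0,b)},\label{e:q}
\end{align}
by the inequalities of H\"older and Markov respectively. By Lemmas \ref{forest}
and \ref{steep}, each tree of a forest satisfies (\ref{e:hyp}) with $\Lambda=1$.
Since $F_b\le M(0,b)$ and $T(0,b)\ge M(0,b)^s$, it follows that
\begin{equation}\label{e:root}
\E\big(F_b^s\one_{S(0,b)}\big)\le2,\qquad
\E\big(F_b^q\one_{S(0,b)}\big)\le2M^\eta\qquad(b\le k).
\end{equation}
Note also that $2(k+1)\le4^k\le M^\zeta$.

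(a) Sum (\ref{e:s}) over $b$ and use (\ref{e:root}). The second bound follows from
the first because $F_k\le M$.

(b) Let $Z=\{M(0,J)>\sqrt\lambda\}$. If $M(0,b)>\sqrt\lambda\ge R^{100\zeta}$, then
after merging the roots any two nodes of depth $b$ are separated. For such $b$,
Lemma~\ref{steep} improves the first bound in (\ref{e:root}) to $2/R$. Summing
(\ref{e:s}) gives the first assertion. Outside $Z$ we have $F_J\le\sqrt\lambda$, so
$F_k>\lambda$ implies $F_k>\sqrt\lambda F_J$. The second assertion now follows from
(\ref{e:q}) and (\ref{e:root}).

(c) As $k$ is even, the result is a tree in our sense. We first check
(\ref{e:hyp}) with $a_0=k$. Only the case $a<k<b$ is new. Two nodes of depth $b$
that split at $i\ge k$ are separated. If they split at $i<k$, then
\[
|\langle\hph_w,\hph_{w'}\rangle|\le M(i,k)^{-0.46}\,M^{s\zeta}M(k,b)^{-0.46},
\]
so they are separated provided that $M(i,b)\ge M^{100s\zeta}$. Let $i_0$ be the
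least $i\in[a,b]$ with $M(i,b)<M^{100s\zeta}$. Among the nodes of depth $b$ that
are steep from $a$, keep only one below each node of depth $i_0$, namely one with
the largest value of $F$. The nodes that are kept are pairwise separated. The sum
of $F$ has dropped by a factor of at most $T(i_0,b)\le M^{100sQ\zeta}$. Thus
Lemma~\ref{steep} gives (\ref{e:hyp}) with $\Lambda=M^{O(\zeta)}$.

On the event in (c), every $b>k$ satisfies $F_b\le M^{1/2}<M(0,b)^\sigma$. Hence
$J\le k$. Moreover, either $F_{k+k'}>\sqrt\lambda F_J$ or
$F_k<F_J/\sqrt\lambda$. The first alternative contributes at most
$M^{O(\eta)}\lambda^{-c/2}$, by (\ref{e:q}) and (\ref{e:root}). The second implies
\[
F_k\le\lambda^{-1/2}\max_{b\le k}F_b\one_{S(0,b)},
\]
an event determined by the node of depth $k$. Apply (a) to the attached trees, and
then (\ref{e:root}). This alternative contributes at most
$M^{O(\eta)}\lambda^{-q/2}$, and $q\ge c$. \qed

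\section{The construction}\label{s:constr}

The embedding alternates forests with an averaging step, which we describe first.

\subsection{Averaging over a small-bias set}

Put $\theta=2\min(1/q,1-1/q)$.

\begin{lemma}\label{bias}
Let $D\le2^l$ be a power of $4$, $D\ge4$. One can compute in time polynomial in
$2^l$ a set $\Gamma\subset\F_2^l$ of $D$ elements, any two of which differ within
the first $\log_2D$ coordinates, such that the operator
$\calm f(u)=\frac1D\sum_{g\in\Gamma}f(u+g)$ satisfies
\[
\|\calm f-\E f\|_{L_q}\le2\,(l/\sqrt D)^\theta\,\|f\|_{L_q}.
\]
\end{lemma}
{\em Proof }\ We follow the powering construction of \cite{AGHP}. For $\xi,\nu$ in
the field with $\sqrt D$ elements, take the first $l$ bits of
$(\xi,\nu,\xi\nu,\xi^2\nu,\ldots,\xi^l\nu)$. On these points, a nontrivial
character of $\F_2^l$ has the form $(-1)^{{\rm Tr}(\alpha\xi+\nu P(\xi))}$, where
$\deg P\le l$ and $(\alpha,P)\ne0$. Its mean is zero if $P=0$. Otherwise, averaging
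over $\nu$ shows that the mean has modulus at most $l/\sqrt D$. So $\calm-\E$ has
norm at most $l/\sqrt D$ on $L_2$. Its norm on $L_1$ and on $L_\infty$ is at most
$2$, and the Riesz--Thorin theorem finishes the proof. \qed

\subsection{An embedding into $L_p(\ell_2)$}

\paragraph{Scales} Choose $\kappa>0$ small enough in terms of $p$, with
$q-\kappa^4$ rational. Set
\[
\beta=\kappa^2,\qquad\eta=\kappa^4,\qquad
\delta\in[\kappa^5,2\kappa^5]\ \mbox{rational},\qquad\zeta=\kappa^6=\beta\eta ,
\]
and fix $m$ as in Section~\ref{s:trees}. Next let $X$ be a large power of $m^3$ such
that $X^\delta$ is a power of $4$. It will depend on $p$ and $\eps$ only.

Given $L\ge2$, put $X_j=X^{4^{L-j}}$ and $D_j=X_j^\delta$ for $1\le j\le L$. Let
$M_j=X_j$ for $j\ge2$, and let $M_1$ be any power of $m^3$ in $[X_1,X_1^5]$. Since
$X$ is large, constant factors and powers of $\log X_j$ can be absorbed in
$X_j^{\zeta}$. Define
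\[
B_L=X,\qquad B_j=M_{j+1}B_{j+1}/D_j\quad(1\le j<L),\qquad n=M_1B_1 .
\]
Downward induction shows that $B_j$ is a power of $2$ in $[X_j^{1/4},X_j]$. In
particular, $M_{j+1}$ divides $B_j$.

For fixed $L$, the possible values of $n$ form a geometric progression with ratio
$m^3$, from $X_1B_1$ to $X_1^5B_1$. The progression for $L+1$ starts at
$X_1^{5-4\delta}B_1$. So every positive integer can be rounded up to a possible
value at the cost of a factor depending on $m$ and $X$ only, and it suffices to
treat these values.

Finally, put
\[
P_j=\frac{n}{B_j}=\frac{M_1\cdots M_j}{D_1\cdots D_{j-1}},\qquad
R=\Big\lceil\frac{XP_L^q}{(M_1\cdots M_L)^s}\Big\rceil .
\]
The last fraction equals $X(M_1\cdots M_L)^\eta(D_1\cdots D_{L-1})^{-q}$, which lies
between $1$ and $X_1^{1/2}$. Thus $R\le X_1$.

\paragraph{The maps} Let $\Omega_0=\{1,\ldots,R\}$. For $1\le j\le L$, take a forest
whose trees are indexed by $\Omega_{j-1}$ and have the even depth $k$ with
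$M(0,k)=M_j$. The leaves of each tree form a set $\Omega_j$ of size $M_j^s$. We
identify it with a space $\F_2^{l}$ by writing the successive choices of a child in
binary, starting at the root. Let $\Gamma_j\subset\Omega_j$ and $\calm_j$ be given by
Lemma~\ref{bias} with $D=D_j$.

Put $\Pi_j=\Omega_0\times\cdots\times\Omega_j$. By the choice of $R$,
\begin{equation}\label{e:count}
XP_L^q\le\#\Pi_L\le2XP_L^q\le2Xn^q .
\end{equation}
For $\omega=(\omega_0,\ldots,\omega_j)\in\Pi_j$ we write
$\omega^i=(\omega_0,\ldots,\omega_i)$. The point $\omega+g$ is obtained by adding
$g$ to the last coordinate. The vector $\varphi_\omega\in\R^{M_j}$ is that of the
leaf $\omega_j$ in the tree $\omega_{j-1}$ of the $j$-th forest.

For functions $y:\Pi_{j-1}\to\R^{M_j}\otimes\R^{B_j}$ and $z:\Pi_j\to\R^{B_j}$,
define functions on $\Pi_j$ by
\[
(\cala_jy)(\omega)=\varphi_\omega^*\,y(\omega^{j-1}),\qquad
(\calg_jz)(\omega)=D_j^{-1/2}\sum_{g\in\Gamma_j}z(\omega+g)\otimes e_g ,
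\]
where $(e_g)$ is the standard basis of $\R^{D_j}$. To compose $\calg_j$ with
$\cala_{j+1}$, we identify
\[
\R^{B_j}\otimes\R^{D_j}=\R^{M_{j+1}}\otimes\big(\R^{B_j/M_{j+1}}\otimes\R^{D_j}\big)
=\R^{M_{j+1}}\otimes\R^{B_{j+1}} .
\]
Thus $\cala_{j+1}$ contracts a tensor factor of $\R^{B_j}$ and leaves the new
factor $\R^{D_j}$ alone. Regarding $x\in\R^n$ as a constant function on $\Pi_0$, set
\[
Vx=\calg_L\cala_L\cdots\calg_1\cala_1x .
\]
This function takes values in a Euclidean space of the constant dimension
$X^{1+\delta}$.

\begin{proposition}\label{block}
For every unit vector $x\in\R^n$ we have $\|Vx\|_{L_2}=1$ and
$\|Vx\|_{L_p}\le1+o(1)$. Here $o(1)\to0$ as $X\to\infty$, uniformly in $L$, $M_1$
and $x$.
\end{proposition}

All the maps $\cala_j$ and $\calg_j$ preserve the $L_2$ norm, so only the second
assertion needs proof. Fix a unit vector $x$ and write $Vx=\calw_jv_j$, where
\[
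v_j=\cala_j\calg_{j-1}\cdots\calg_1\cala_1x,\qquad
\calw_j=\calg_L\cala_L\cdots\cala_{j+1}\calg_j .
\]
Note that $(\calw_jz)(\omega)$ depends only on the values of $z$ at the points
$\omega^j+g$, $g\in\Gamma_j$. The maps $\calg_i$ are contractions on $L_p$ by
convexity, and $\prod_{i>j}M_i\le X_j^{1/3}$. So Proposition~\ref{tree}(a) gives
\begin{equation}\label{e:W}
\|\calw_jz\|_{L_p}^p\le X_j^\zeta\Big(\prod_{i>j}M_i^\eta\Big)\|z\|_{L_p}^p
\le X_j^{2\eta}\|z\|_{L_p}^p .
\end{equation}
A function that arises at stage $j$ will be called {\em negligible} if its $L_p$
norm is at most $X_j^{-c_1}$, for some $c_1>0$ depending on $p$ only. We shall meet
at most two of them per stage, so their norms add up to $o(1)$.

\subsection{The largest values}

For $\omega\in\Pi_j$ with $j\ge1$, let $A_\omega$ be the linear map
$x\mapsto P_j^{-1/2}v_j(\omega)$. Let $G_\omega$ be the map obtained by stacking the
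$A_{\omega+g}$, $g\in\Gamma_j$. For $\omega\in\Pi_0$ put $G_\omega=I$. Up to the
order of the tensor factors,
\[
A_\omega=\hph_\omega^*\,G_{\omega^{j-1}},\qquad
G_\omega=(C_\omega\otimes I_{B_j})\,G_{\omega^{j-1}},
\]
where $C_\omega$ is the $D_j\times M_j$ matrix with rows $\hph_{\omega+g}$.

\begin{lemma}\label{gram}
Let $j\ge1$ and $\omega,\omega'\in\Pi_j$. Then
$\|G_\omega G_\omega^*-I\|\le X_j^{-0.4}$. If
$\omega^{j-1}\ne(\omega')^{j-1}$, then $\|A_\omega A_{\omega'}^*\|\le X_j^{-1/3}$.
\end{lemma}
{\em Proof }\ Two distinct leaves $\omega+g$ and $\omega+g'$ differ within the first
$\log_2D_j$ bits. So they split at a depth $a$ with $M(0,a)\le T(0,a)\le D_j$.
Lemma~\ref{forest} gives
\[
\|C_\omega C_\omega^*-I\|\le D_j(D_j/M_j)^{0.46}\le X_j^{-0.44},
\]
and in particular $\|C_\omega\|^2\le2$. The first assertion follows by induction on
$j$, since $X_j^{-0.44}+2X_j^{-1.6}\le X_j^{-0.4}$.

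For the second, put $\psi=\omega^{j-1}$ and $\psi'=(\omega')^{j-1}$. The operator
$A_\omega A_{\omega'}^*$ is obtained by contracting $G_\psi G_{\psi'}^*$ with
$\hph_\omega$ on the left and $\hph_{\omega'}$ on the right. If $\psi$ and $\psi'$
differ before their last coordinate, then by induction
$\|G_\psi G_{\psi'}^*\|\le D_{j-1}X_{j-1}^{-1/3}\le X_j^{-1}$, and we are done.

Otherwise they differ exactly in the last coordinate. Then $\omega$ and $\omega'$ use
different trees of the $j$-th forest, and
$|\langle\hph_\omega,\hph_{\omega'}\rangle|\le X_j^{-0.46+O(\zeta)}$. This settles
the case $j=1$. If $j\ge2$, apply the first assertion to the common prefix of $\psi$
and $\psi'$ (for $j=2$ the map of this prefix is $I$). It shows that
$G_\psi G_{\psi'}^*$ is within $X_j^{-1}$ of $C_\psi C_{\psi'}^*\otimes I_{B_{j-1}}$.
The contraction acts on a factor of $\R^{B_{j-1}}$. Hence
$\|A_\omega A_{\omega'}^*\|\le2|\langle\hph_\omega,\hph_{\omega'}\rangle|+X_j^{-1}
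\le X_j^{-1/3}$. \qed

\medskip
For $\omega\in\Pi_j$ put $\rho(\omega)=|A_\omega x|^2=|v_j(\omega)|^2/P_j$. Since
$\#\Omega_j=M_j^s$, Proposition~\ref{tree}(a) says that
\begin{equation}\label{e:one}
\sum_{\omega:\ \omega^{j-1}=\psi}\rho(\omega)^s\le M_j^{2\zeta}\,|G_\psi x|^{2s}
\qquad(\psi\in\Pi_{j-1}).
\end{equation}
On small sets, a bound of the same strength holds for all $\psi$ together.

\begin{lemma}\label{peaks}
If $E\subset\Pi_j$ and $\#E\le X_j^{1/4}$, then
$\sum_{\omega\in E}\rho(\omega)^s\le X_j^{O(\zeta)}$.
\end{lemma}
{\em Proof }\ Let $r<2$ be the exponent conjugate to $2s$, and let
$(u_\omega)_{\omega\in E}$ be vectors in $\R^{B_j}$ with $\sum|u_\omega|^r=1$. Split
$E$ into the classes $E_\psi=\{\omega\in E:\omega^{j-1}=\psi\}$. The bound
(\ref{e:one}) holds for all $x$, and $\|G_\psi\|^2\le2$. So, by duality,
\[
\Big|\sum_{\omega\in E_\psi}A_\omega^*u_\omega\Big|^2
\le2M_j^{2\zeta}\Big(\sum_{\omega\in E_\psi}|u_\omega|^r\Big)^{2/r}.
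\]
Sum this over $\psi$, and estimate the terms between different classes by
Lemma~\ref{gram}. Using $r<2$, we get
\[
\Big|\sum_{\omega\in E}A_\omega^*u_\omega\Big|^2
\le2M_j^{2\zeta}+X_j^{-1/3}\Big(\sum_{\omega\in E}|u_\omega|\Big)^2
\le2M_j^{2\zeta}+X_j^{-1/3}\#E\le X_j^{O(\zeta)}.
\]
A second use of duality gives the lemma. \qed

\medskip
Define the set of {\em heavy} points and its neighborhood by
\[
H_j=\{\omega\in\Pi_j:\rho(\omega)>X_j^{-1/(8q)}\},\qquad U_j=H_j+\Gamma_j .
\]
We have $\#H_j\le X_j^{1/5}$. Indeed, a subset of $H_j$ of size
$\lceil X_j^{1/5}\rceil$ would have $\sum\rho^s\ge X_j^{1/5-1/8}$, contrary to
Lemma~\ref{peaks}. Hence both $U_j$ and $U_j+\Gamma_j$ have at most $X_j^{1/4}$
elements.

\begin{lemma}\label{light}
If $E\subset\Pi_j\setminus H_j$ and
$\sum_{\omega\in E}\rho(\omega)^s\le X_j^{O(\delta)}$, then $\calw_j(\one_Ev_j)$ is
negligible.
\end{lemma}
{\em Proof }\ We have $\sum_E\rho^q\le X_j^{-\eta/(8q)+O(\delta)}$ and
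$\|\one_Ev_j\|_{L_p}^p=(P_j^q/\#\Pi_j)\sum_E\rho^q$. By (\ref{e:count}),
\[
\frac{P_j^q}{\#\Pi_j}\prod_{i>j}M_i^\eta
=\frac{(P_L\,D_j\cdots D_{L-1})^q}{\#\Pi_L}\le X_j^{O(\delta)} .
\]
Now use the first inequality in (\ref{e:W}), and $\delta\le2\kappa\eta$. \qed

\subsection{Combining the stages}

{\em Proof of Proposition~\ref{block}} \ Put $\lambda_j=X_j^\beta$. We run the
construction again, but at stage $j$ we set aside the points where the squared
length has grown by a factor of more than $\lambda_j$. Precisely, let $y_0=x$. Given
$y_{j-1}$, write $\cala_jy_{j-1}=y_j'+z_j$, where $z_j$ is the restriction of
$\cala_jy_{j-1}$ to the points $\omega$ with
\[
|(\cala_jy_{j-1})(\omega)|^2>\lambda_j|y_{j-1}(\omega^{j-1})|^2 ,
\]
and put $y_j=\calg_jy_j'$. By linearity,
\begin{equation}\label{e:split}
Vx=y_L+\sum_{j=1}^L\calw_jz_j .
\end{equation}

{\em Step 1: the main term.} Fix $\psi\in\Pi_{j-1}$ with $y_{j-1}(\psi)\ne0$. For
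$w\in\Omega_j$ put $f(w)=|y_j'(\psi,w)|^2/|y_{j-1}(\psi)|^2$. Then $\E f\le1$, and
Proposition~\ref{tree}(a) gives
$\E f^q\le\lambda_j^\eta\,\E f^s\le X_j^{O(\zeta)}$. By Lemma~\ref{bias},
\[
\|\calm_jf\|_{L_q}\le1+X_j^{-\theta\delta/2+O(\zeta)}\le1+X_j^{-\theta\delta/4}.
\]
Since $|y_j(\psi,\cdot)|^2=|y_{j-1}(\psi)|^2\calm_jf$, we conclude that, for all $j$,
\begin{equation}\label{e:good}
\|y_j\|_{L_p}^2\le\prod_{i\le j}\big(1+X_i^{-\theta\delta/4}\big)=1+o(1).
\end{equation}

{\em Step 2: the terms with $j\ge2$.} Fix $\chi\in\Pi_{j-2}$ and put
$\xi=y_{j-2}(\chi)$. For each $g\in\Gamma_{j-1}$ we form a tree as in
Proposition~\ref{tree}(c). Start from the tree of the $(j-1)$-th forest that is used
at $\chi$. For every $u\in\Omega_{j-1}$, attach to its leaf $u+g$ the tree $u$ of
the $j$-th forest. Give this tree the input $\xi$. Let $Y_g(u)$ be the value of $F$
at the node $u+g$, and let $Y_g'(u,w)$ be its value at the leaf $w$ below that node.
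Let $I_g(u)$ be the indicator of $Y_g(u)\le\lambda_{j-1}|\xi|^2$. Because $\cala_j$
leaves the factor $\R^{D_{j-1}}$ alone,
\[
|y_{j-1}(\chi,u)|^2=\E_g\,I_gY_g,\qquad
|(\cala_jy_{j-1})(\chi,u,w)|^2=\E_g\,I_gY_g' ,
\]
where $\E_g$ is the average over $\Gamma_{j-1}$. Where $z_j\ne0$, the second
quantity exceeds $\lambda_j$ times the first. So the terms with
$Y_g'\le\lambda_jY_g/2$ account for at most half of it, and
\[
|z_j(\chi,u,w)|^2\le2\,\E_g\,I_gY_g'\one_{\{Y_g'>\lambda_jY_g/2\}} .
\]
Raise this to the power $q$, use Jensen's inequality in $g$, and average over
$(u,w)$. Proposition~\ref{tree}(c) applies to each $g$, since $M_j$ and
$\lambda_{j-1}$ are both at most $M_{j-1}^{1/4}$. Averaging also over $\chi$, and
using $M_{j-1}\le X_j^{20}$, we obtain
\[
\|z_j\|_{L_p}^p\le X_j^{-c\beta/2+O(\eta)}\|y_{j-2}\|_{L_p}^p .
\]
As $\eta=\kappa^2\beta$, (\ref{e:W}) and (\ref{e:good}) show that $\calw_jz_j$ is
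negligible.

{\em Step 3: the term with $j=1$.} Here $z_1$ is the restriction of $v_1$ to the set
$\{|v_1|^2>\lambda_1\}$. We have $\lambda_1\ge R^{200\zeta}$, so
Proposition~\ref{tree}(b) provides a set $Z\subset\Pi_1$ with
\[
\|\one_{Z^c}z_1\|_{L_p}^p\le X_1^{-c\beta/2+O(\eta)},\qquad
\sum_{\omega\in Z}\rho(\omega)^s=R\;\E\big(|v_1|^{2s}\one_Z\big)\le M_1^{2\zeta}.
\]
Thus $\calw_1(\one_{Z^c}z_1)$ is negligible by (\ref{e:W}), and
$\calw_1(\one_{Z\setminus H_1}z_1)$ is negligible by Lemma~\ref{light}. The remaining
part, $\calw_1(\one_{Z\cap H_1}z_1)$, vanishes outside
$U=\{\omega\in\Pi_L:\omega^1\in U_1\}$. Together with (\ref{e:split}) and the first
two steps, this proves
\[
\|\one_{U^c}Vx\|_{L_p}\le1+o(1).
\]

{\em Step 4: the set $U$.} Here we estimate $Vx$ itself. For $j\ge2$ let
\[
E_j=\{\omega\in\Pi_j\setminus H_j:\ \omega^{j-1}\in U_{j-1}\}.
\]
For $\psi\in\Pi_{j-1}$ we have $|G_\psi x|^2=\sum_{g\in\Gamma_{j-1}}\rho(\psi+g)$. So
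(\ref{e:one}), H\"older's inequality and Lemma~\ref{peaks} give
\[
\sum_{E_j}\rho^s\le M_j^{2\zeta}\sum_{\psi\in U_{j-1}}|G_\psi x|^{2s}
\le M_j^{2\zeta}D_{j-1}^s\sum_{U_{j-1}+\Gamma_{j-1}}\rho^s\le X_j^{O(\delta)} .
\]
By Lemma~\ref{light}, $\calw_j(\one_{E_j}v_j)$ is negligible.

If $\omega\in U\setminus U_L$, there is $j\ge2$ with $\omega^{j-1}\in U_{j-1}$ and
$\omega^j\notin U_j$. All the points $\omega^j+g$, $g\in\Gamma_j$, then lie in
$E_j$, and so $Vx$ agrees with $\calw_j(\one_{E_j}v_j)$ at $\omega$. Hence
$\|\one_{U\setminus U_L}Vx\|_{L_p}=o(1)$. Finally,
$|(Vx)(\omega)|^2=(P_L/D_L)|G_\omega x|^2\le2P_L$ for every $\omega$. By
(\ref{e:count}),
\[
\|\one_{U_L}Vx\|_{L_p}^p\le X^{1/4}\,\frac{(2P_L)^q}{\#\Pi_L}\le2^qX^{-3/4}.
\]
Adding the three estimates proves the proposition. \qed

\medskip\noindent
{\em Proof of Theorem~\ref{main}} \ Let $x$ be a unit vector. By
Proposition~\ref{block} and H\"older's inequality,
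$\|Vx\|_{L_1}\ge\|Vx\|_{L_p}^{-p/(p-2)}\ge1-o(1)$. We can therefore fix
$X=X(p,\eps)$ so that $\|Vx\|_{L_r}$ is within $\eps/3$ of $1$ for all $r\in[1,p]$.

It remains to pass from values in $\R^d$, $d=X^{1+\delta}$, to scalars. Fix a
rational $N_0\times d$ matrix $A_0$ such that $\|A_0\xi\|_{L_r}/\gamma_r$ is within
$\eps/3$ of $1$ for all unit $\xi\in\R^d$ and all $r\in[1,p]$. One exists: apply the
uniform law of large numbers on the compact set $S^{d-1}\times[1,p]$ to independent
Gaussian rows, and approximate by rationals. Let $Ax$ be the list of all
coordinates of the vectors $A_0\,(Vx)(\omega)$, $\omega\in\Pi_L$. Then $A$ satisfies
the required inequalities, and $N=N_0\,\#\Pi_L\le2XN_0\,n^{p/2}$ by (\ref{e:count}).

The matrix $A_0$ and the two families from Lemma~\ref{frame} do not depend on $n$.
They form a finite table built into the algorithm. The forests and the sets
$\Gamma_j$ are computed in polynomial time by Lemmas \ref{forest} and \ref{bias}. All
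entries are rational, since each $D_j$ is a power of $4$.

To compute $Ax$, make $R$ copies of $x$, and then apply the levels of the trees and
the maps $\calg_j$ in order. Each of these steps at least doubles the amount of data
and takes $O(m^2)$ operations per number produced. The total cost, including that
of applying $A_0$, is therefore $O_{p,\eps}(N)$. \qed

\medskip\noindent
{\em Proof of Corollary~\ref{all}} \ Let $C=C(p,1/2)$. If $N<2Cn$, the coordinate
embedding has distortion $n^{1/2-1/p}=O_p(\sqrt n\,N^{-1/p})$. Otherwise let $d$ be
the largest integer in $[1,n]$ with $2Cnd^{p/2-1}\le N$. Split the $n$ coordinates
into $k\le2n/d$ blocks of size at most $d$, and apply Theorem~\ref{main} to each
block. This uses at most $N$ coordinates and has distortion at most
$3k^{1/2-1/p}$. By maximality, either $d=n$ or $2Cn(2d)^{p/2-1}>N$. In both cases
the distortion is $O_p(1+\sqrt n\,N^{-1/p})$. \qed

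\begin{thebibliography}{99}

\bibitem{AGHP} N.~Alon, O.~Goldreich, J.~H{\aa}stad and R.~Peralta. Simple
constructions of almost $k$-wise independent random variables. {\em Random
Structures Algorithms} 3 (1992), 289--304.

\bibitem{BSS} J.~Batson, D.~Spielman and N.~Srivastava. Twice-Ramanujan
sparsifiers. {\em SIAM J. Comput.} 41 (2012), 1704--1721.

\bibitem{BDGJN} G.~Bennett, L.~E.~Dor, V.~Goodman, W.~B.~Johnson and C.~M.~Newman.
On uncomplemented subspaces of $L_p$, $1<p<2$. {\em Israel J. Math.} 26 (1977),
178--187.

\bibitem{Bou} J.~Bourgain. Bounded orthogonal systems and the $\Lambda(p)$-set
problem. {\em Acta Math.} 162 (1989), 227--245.

\bibitem{BD} J.~Bourgain and C.~Demeter. The proof of the $l^2$ decoupling
conjecture. {\em Ann. of Math.} 182 (2015), 351--389.

\bibitem{DK} F.~Dai and E.~Kosov. Equal-weight sampling discretization of $L_p$
norms for $p>2$. arXiv:2612.13782.

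\bibitem{FLM} T.~Figiel, J.~Lindenstrauss and V.~D.~Milman. The dimension of almost
spherical sections of convex bodies. {\em Acta Math.} 139 (1977), 53--94.

\bibitem{GLR} V.~Guruswami, J.~R.~Lee and A.~Razborov. Almost Euclidean subspaces
of $\ell_1^N$ via expander codes. {\em Combinatorica} 30 (2010), 47--68.

\bibitem{Ind} P.~Indyk. Uncertainty principles, extractors, and explicit embeddings
of $\ell_2$ into $\ell_1$. {\em Proc. STOC}, 2007.

\bibitem{IS} P.~Indyk and S.~Szarek. Almost-Euclidean subspaces of $\ell_1^N$ via
tensor products: a simple approach to randomness reduction. {\em Proc.
APPROX-RANDOM}, 2010. arXiv:1001.0041.

\bibitem{Kon} H.~K\"onig. Isometric imbeddings of Euclidean spaces into finite
dimensional $l_p$-spaces. {\em Banach Center Publ.} 34 (1995), 79--87.

\bibitem{LW} I.~{\L}aba and H.~Wang. Decoupling and near-optimal restriction
estimates for Cantor sets. {\em Int. Math. Res. Not.} (2018), 2944--2966.

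\bibitem{PT} D.~M.~Pellegrino and E.~V.~Teixeira. Sharp discretization of $L_p$
norms. arXiv:2611.40087.

\bibitem{Rud} W.~Rudin. Trigonometric series with gaps. {\em J. Math. Mech.} 9
(1960), 203--227.

\bibitem{Sch} G.~Schechtman. Tight embedding of subspaces of $L_p$ in $\ell_p^n$
for even $p$. {\em Proc. Amer. Math. Soc.} 139 (2011), 4419--4421.

\bibitem{Schu} L.~J.~Schulman. Coding for interactive communication. {\em IEEE
Trans. Inform. Theory} 42 (1996), 1745--1756.

\bibitem{SW} S.~Szarek and P.~Wolff. Radii of Euclidean sections of
$\ell_p$-balls. arXiv:2410.15118.

\bibitem{Tom} P.~A.~Tomas. A restriction theorem for the Fourier transform.
{\em Bull. Amer. Math. Soc.} 81 (1975), 477--478.

\end{thebibliography}

\end{document}
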